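\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,url}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\spt}{spt}

\begin{document}
\title[The stretch locus of infinity-harmonic maps]{The stretch locus of infinity-harmonic maps between hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Daskalopoulos and Uhlenbeck construct best Lipschitz maps $u$ between closed hyperbolic surfaces as limits of minimizers of $p$-Schatten integrals, and prove that the normalized energy concentrates on Thurston's canonical lamination $\lambda$. They conjectured that $\lambda$ is the entire maximum stretch locus $\lambda_u$ of $u$. We prove that $\lambda_u$ is always a geodesic lamination, made of $\lambda$ and at most finitely many isolated leaves, and that it is exactly the set off which the energy decays exponentially in $p$. We then settle the conjecture. For maps homotopic to the identity it is true in genus two and false in every higher genus. In any homotopy class it is true when every orientable component of $\lambda$ is a closed geodesic. The main tool is a maximum principle which yields comparison with cones on the stretch locus.
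\end{abstract}
\maketitle

\section{Introduction}

Thurston's asymmetric metric on Teichm\"uller space is defined by the smallest Lipschitz constant of a map between two hyperbolic surfaces (cf. \cite{thurston}). Fix closed oriented hyperbolic surfaces $M$, $N$ and a homotopy class of maps $M\to N$ with best Lipschitz constant $L>1$. A best Lipschitz map $f$ has a stretch locus $\lambda_f$, the set where its local Lipschitz constant equals $L$. This set can be large. The intersection $\lambda$ of all the sets $\lambda_f$ is a geodesic lamination, called the canonical lamination, and $f$ is called \emph{optimal} if $\lambda_f=\lambda$ (cf. \cite{GK}).

Daskalopoulos and Uhlenbeck \cite{DU2} select best Lipschitz maps by analysis. They consider minimizers $u_p$ of
\[
J_p(f)=\int_M e(f),\qquad e(f)=\Tr Q(df)^p=s_1(df)^p+s_2(df)^p,
\]
where $s_1\ge s_2$ are the singular values. A uniform limit $u$ of the $u_p$ along a sequence $p\to\infty$ is a best Lipschitz map, which they call \emph{infinity-harmonic}. Their support theorem \cite[Theorem 7.1]{DU2} concerns the probability measures
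\[
m_p=J_p(u_p)^{-1}e(u_p)*1,
\]
denoted there by $|S_{p-1}|$. It states that every weak limit of the $m_p$ is supported in $\lambda$. The limits are transverse measures on $\lambda$ (cf. \cite{DU3}).

The support theorem does not say that $u$ stretches by less than $L$ away from $\lambda$. To conclude this one needs the energy there to be exponentially small. The optimality of $u$ is left open in \cite{DU2}, where it is announced for $\lambda$ a union of closed geodesics, and it is conjectured in general in \cite{talk}. For maps to the circle, $\lambda_u$ is a geodesic lamination by comparison with cones (cf. \cite{cones}, \cite{DU1}). To our knowledge even this much was not known for maps between surfaces; the obstacle, noted in \cite[Section 9]{DU1}, is the absence of a maximum principle. Other approaches to vector valued problems are those of Sheffield--Smart \cite{SS}, who describe smooth solutions in the plane, and Moser \cite{moser}, who attaches dual currents to a wide class of critical points. Neither determines $\lambda_u$.

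This paper has two aims: to find the exact set on which the energy concentrates at the exponential scale, and to decide the conjecture. We describe the results section by section.

Section~\ref{sec:est} contains estimates for $u_p$ with explicit dependence on $p$. They already give a rate in the support theorem.

\begin{theorem}\label{thm:rate}
If $A\subset M\setminus\lambda$ is compact, then $m_p(A)=O(\log p/p)$.
\end{theorem}

In Section~\ref{sec:max} we prove a maximum principle on the set where $m_p$ is not exponentially small. In Section~\ref{sec:lam} we use it to identify that set. The result is the sharp exponential form of the support theorem.

\begin{theorem}\label{thm:main}
Let $u=\lim u_p$ be an infinity-harmonic map, and let $p$ run through the sequence defining $u$.
\begin{itemize}
\item[$(i)$] The set $\lambda_u$ is a geodesic lamination, and $u$ multiplies arc length on its leaves by $L$. It is the union of $\lambda$ and at most finitely many isolated non-closed leaves.
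\item[$(ii)$] If $A\subset M\setminus\lambda_u$ is compact, then $m_p(A)\le e^{-cp}$ for some $c>0$ and all large $p$.
\item[$(iii)$] If $U$ is an open set which meets $\lambda_u$, then $m_p(U)^{1/p}\to1$.
\end{itemize}
\end{theorem}

Thus $u$ is optimal exactly when the support theorem holds with an exponential rate. In Section~\ref{sec:opt} we exclude the additional leaves in two situations. A lamination is \emph{orientable} if its leaves can be oriented continuously.

\begin{theorem}\label{thm:opt}
Every infinity-harmonic map is optimal if either
\begin{itemize}
\item[$(i)$] each orientable connected component of $\lambda$ is a closed geodesic, or
\item[$(ii)$] $M$ has genus two and the maps are homotopy equivalences.
\end{itemize}
\end{theorem}

In Section~\ref{sec:ex} we show that the conjecture fails in all remaining genera.

\begin{theorem}\label{thm:ex}
Let $M$ be any closed hyperbolic surface of genus at least three. There are surfaces $N$, arbitrarily close to $M$ in Teichm\"uller space, such that no infinity-harmonic map $M\to N$ homotopic to the identity is optimal. The canonical lamination can be chosen to be minimal, or to have only two leaves.
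\end{theorem}

The reason for the failure is as follows. A best Lipschitz map can slide along an orientable component of $\lambda$, within an interval which depends on the whole surface. If the component is not a closed geodesic, the energy near it prefers one position, and that position need not lie in the interval.

We do not address the uniqueness of $u$ or of the limit of $m_p$ (cf. \cite{DU3}), and we do not claim that the rate in Theorem~\ref{thm:rate} is best possible.

\section{Estimates for the $p$-approximations}\label{sec:est}

In this section we collect the equations satisfied by $u_p$ and the consequences of convexity that we need. The only regularity used in the paper is Proposition~\ref{prop:RH}. We end with the proof of Theorem~\ref{thm:rate}.

\subsection{Preliminaries}
We use the same letter for a map in the homotopy class and its equivariant lift $\HH\to\HH$, and for a subset of $M$ and its preimage. Any two such lifts are a bounded distance apart. We write $L_f(x)$ for the local Lipschitz constant. An $L$-Lipschitz map \emph{stretches} a geodesic or a segment in $\HH$ if it multiplies all distances on it by $L$. For a segment it is enough to check this on the endpoints. The exponent $p$ is always large, and $C,c$ are positive constants independent of $p$.

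\begin{theorem}[{\cite[Theorem 1.3]{GK}}]\label{thm:GK}
The set $\lambda$ is a nonempty geodesic lamination, every best Lipschitz map stretches its leaves, and optimal maps exist.
\end{theorem}

By Jensen's inequality,
\begin{equation}\label{bases}
e(f)=\max\big(|df\,\xi_1|^p+|df\,\xi_2|^p\big),
\end{equation}
the maximum being over orthonormal bases. It is attained at an eigenbasis of $df^Tdf$, for which $|df\,\xi_i|=s_i$. Unless we say otherwise, $s_i$ and $\xi_i$ refer to $du_p$. We put $e_p=e(u_p)$ and $\cS_p=S_{p-1}(du_p)=Q(du_p)^{p-2}du_p$. Thus $\cS_p\xi_i=s_i^{p-2}du_p\xi_i$ and $|\cS_p|\le2e_p^{1-1/p}$.

Variations in the target and in the domain give (cf. \cite[Sections 2.2 and 4.1]{DU2})
\begin{align}
\int_M\langle\cS_p,DY\rangle=\int_M\sum_i s_i^{p-2}\langle du_p\xi_i,D_{\xi_i}Y\rangle&=0,\label{EL}\\
\int_M\sum_i\Big(s_i^p-\frac{e_p}p\Big)\langle\xi_i,D_{\xi_i}X\rangle&=0.\label{EM}
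\end{align}
Here $Y$ is a $W^{1,p}$ section of $u_p^{-1}TN$ and $X$ is a smooth vector field. Both equations also hold on $\HH$ for compactly supported fields.

Comparison with a best Lipschitz map gives $J_p(u_p)\le CL^p$. By Morrey's inequality the $u_p$ are uniformly bounded in $C^{1-2/p}$. In particular,
\begin{equation}\label{osc}
d(u_p(x),u_p(x'))\le C/p\quad\text{if }d(x,x')\le4/p.
\end{equation}

\subsection{Convexity}
Let $f_0,f_1$ be $W^{1,p}$ maps from an open subset of $\HH$ to $\HH$. Set $w=\exp_{f_0}^{-1}f_1$, $\delta=|w|$ and $f_t=\exp_{f_0}(tw)$. In this subsection $s_i,\xi_i$ refer to $df_0$. The field $V_i(t)=df_t\,\xi_i$ is a Jacobi field with $V_i'(0)=D_{\xi_i}w$. Let $V_i^\perp$ be its component normal to the geodesic.

\begin{lemma}\label{lem:conv}
The following hold almost everywhere:
\begin{itemize}
\item[$(i)$] $e(f_{1/2})\le\frac12\big(e(f_0)+e(f_1)\big)-\frac14\big(e(f_0)^{1/2}-e(f_1)^{1/2}\big)^2$.
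\item[$(ii)$] $\langle S_{p-1}(df_0),Dw\rangle\le\sum_i s_i^{p-1}\big(s_1(df_1)-s_i\big)$.
\item[$(iii)$] The quantity $e(f_1)-e(f_0)-p\langle S_{p-1}(df_0),Dw\rangle$ is at least
\[
p\sum_i s_i^{p-2}\int_0^1(1-t)\big(|V_i'|^2+\delta^2|V_i^\perp|^2\big)\,dt.
\]
\end{itemize}
\end{lemma}
\begin{proof}
The norm of a Jacobi field in $\HH$ is convex, which gives $(ii)$. Together with \eqref{bases} and Minkowski's inequality, it shows that $e(f_t)^{1/p}$ is convex in $t$. Hence so is $e(f_t)^{1/2}$, and squaring its midpoint inequality gives $(i)$. For $(iii)$, start from
\begin{equation}\label{tangent}
|V_i(1)|^p-s_i^p\ge\tfrac p2s_i^{p-2}\big(|V_i(1)|^2-|V_i(0)|^2\big).
\end{equation}
Apply Taylor's formula with $\frac12(|V_i|^2)''=|V_i'|^2+\delta^2|V_i^\perp|^2$, sum over $i$, and use \eqref{bases}.
\end{proof}

\begin{corollary}[cf. {\cite[Section 2.3]{DU2}}]\label{cor:unique}
In a class of nonzero degree, $u_p$ is unique.
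\end{corollary}
\begin{proof}
For two minimizers, the quantity in $(iii)$ has integral zero, so it vanishes almost everywhere. Where $s_i>0$ this gives $V_i'=0$ and $\delta V_i^\perp=0$. Where $s_i=0$, equality in \eqref{tangent} gives $V_i\equiv0$. So $Dw=0$ and $\delta$ is constant. If $\delta>0$, then $df_0$ has rank at most one and the degree is zero.
\end{proof}

\subsection{A reverse H\"older inequality}
The next estimate is a scalar version, at scale $1/p$, of the regularity theorem in \cite[Section 5]{DU2}. For the energy density alone there is a short proof by difference quotients.

\begin{proposition}\label{prop:RH}
For every $x\in M$,
\[
\|e_p\|_{L^2(B_{1/p}(x))}\le Cp^3\int_{B_{2/p}(x)}e_p.
\]
In particular $e_p\in L^2(M)$, and \eqref{EM} holds for all $X\in W^{1,2}$.
\end{proposition}
\begin{proof}
Let $r=1/p$. In normal coordinates at $x$, let $X$ be a coordinate field multiplied by a standard cutoff which is $1$ on $B_{3r/2}$ and supported in $B_{2r}$. Let $\Psi_t$ be its flow and $I(t)=J_p(u_p\circ\Psi_t)$. After a change of variables,
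\[
I(t)=\int_M F(du_p\,A_t)\,j_t,\qquad F(A)=\Tr(A^TA)^{p/2}.
\]
Here $A_t$ is the matrix of $d\Psi_t\circ\Psi_{-t}$ in an orthonormal frame and $j_t$ is the Jacobian of $\Psi_{-t}$. For $k=1,2$, their $k$-th derivatives at $t=0$ are $O(r^{-k})$ and vanish outside $B_{2r}$. The function $F$ is $C^2$, with $|D^kF(A)|\le Cp^ks_1(A)^{p-k}$. Indeed, the Hessian of $P\mapsto\Tr h(P)$ on symmetric matrices is given by divided differences of $h'$ (cf. \cite[Theorem V.3.3]{bhatia}). Since $I'(0)=0$,
\[
\limsup_{t\to0}\frac{I(t)-I(0)}{t^2}\le\frac{Cp^2}{r^2}\int_{B_{2r}}e_p.
\]
The midpoint of $u_p$ and $u_p\circ\Psi_t$ has energy at least $I(0)$. So Lemma~\ref{lem:conv}$(i)$ gives
\[
\int_M\big(e(u_p\circ\Psi_t)^{1/2}-e_p^{1/2}\big)^2\le2\big(I(t)-I(0)\big).
\]
For small $t$ we also have $e(u_p\circ\Psi_t)^{1/2}=(1+O(p|t|/r))\,e_p^{1/2}\circ\Psi_t$. Hence $g=e_p^{1/2}$ is in $H^1(B_r)$, with $\int_{B_r}|dg|^2\le Cp^2r^{-2}\int_{B_{2r}}e_p$. Now apply the Sobolev inequality $\|g\|_{L^4(B_r)}^2\le Cr^{-1}\int_{B_r}(r^2|dg|^2+g^2)$.
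\end{proof}

\subsection{A rate in the support theorem}

\begin{lemma}\label{lem:lower}
We have $cL^p/p\le J_p(u_p)\le CL^p$.
\end{lemma}
\begin{proof}
Only the lower bound remains. Let $\ell$ be a unit speed leaf of $\lambda$ in $\HH$. By Fubini's theorem, among the curves parallel to $\ell([k,k+1])$ at distance at most $1/p$ there is one on which $u_p$ is absolutely continuous and $\int e_p\,dt\le CpJ_p(u_p)$. By H\"older's inequality and \eqref{osc},
\[
d\big(u_p(\ell(k)),u_p(\ell(k+1))\big)\le C/p+\cosh(1/p)\big(CpJ_p(u_p)\big)^{1/p}.
\]
The map $u_p$ is a bounded distance from a map which stretches $\ell$. Averaging over $k$ shows that the right side is at least $L$, and the bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
As in \cite[Section 7]{DU2}, we compare $u_p$ with an optimal map $f$. By \eqref{EL} and Lemma~\ref{lem:conv}$(ii)$,
\[
0\le\int_M\sum_i s_i^{p-1}\big(s_1(df)-s_i\big).
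\]
On $A$ we have $s_1(df)\le L-2c$ for some $c>0$. Treating separately $s\ge L-c$ and $s<L-c$, we find
\[
s^{p-1}(L-2c-s)\le-(c/L)s^p+C(L-c)^p.
\]
Off $A$ we use $s_1(df)\le L$. Splitting at $s=L(1-2\log p/p)$, we find
\[
s^{p-1}(L-s)\le C(\log p/p)s^p+Cp^{-2}L^p.
\]
Therefore $\int_Ae_p\le C(\log p/p)J_p(u_p)+Cp^{-2}L^p$. Divide by $J_p(u_p)$ and use Lemma~\ref{lem:lower}.
\end{proof}

\section{The maximum principle}\label{sec:max}

From now on $u=\lim u_p$ is infinity-harmonic and $p$ runs through the defining sequence. We introduce the set where the energy is not exponentially small and prove a maximum principle on it.

\subsection{The concentration set}

\begin{definition}
Let
\[
\Lambda(x)=\lim_{r\to0}\ \limsup_{p\to\infty}\Big(\int_{B_r(x)}e_p\Big)^{1/p},\qquad K=\{x:\Lambda(x)=L\}.
\]
\end{definition}

\begin{lemma}\label{lem:Lambda}
The function $\Lambda$ is upper semicontinuous and at most $L$, so $K$ is closed. Moreover:
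\begin{itemize}
\item[$(i)$] If $\Lambda<L'$ on a compact set $A$, then $A$ has a neighborhood $U$ with $\int_U(e_p+|\cS_p|)\le(L')^p$ for large $p$.
\item[$(ii)$] On a ball $B\subset\HH$, the Lipschitz constant of $u$ is at most $\liminf(\int_Be_p)^{1/p}$. Hence $L_u(x)\le\Lambda(x)$ and $\lambda_u\subset K$.
\end{itemize}
\end{lemma}
\begin{proof}
The first sentence is clear, and $(i)$ follows from a finite cover and H\"older's inequality. For $(ii)$, fix $y\in\HH$. The functions $d(u_p,y)$ converge uniformly to $d(u,y)$, and their gradients are bounded by $e_p^{1/p}$. Apply lower semicontinuity of the $L^q(B)$ norm of the gradient and let $q\to\infty$. This gives the stated Lipschitz bound for $d(u,y)$, and $y$ is arbitrary.
\end{proof}

\subsection{The weighted equations}

\begin{theorem}\label{thm:max}
Let $x_0\in K$, and let $\phi$ and $\psi$ be smooth functions near $x_0$ and $u(x_0)$. Suppose that the restriction of $\psi\circ u-\phi$ to $K$ has a local maximum at $x_0$. Then
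\[
L^2\min_{|\eta|=1}D^2\psi_{u(x_0)}(\eta,\eta)\le\max_{|\xi|=1}D^2\phi_{x_0}(\xi,\xi).
\]
\end{theorem}

The statement resembles White's maximum principle for the area blow-up set of minimal varieties \cite{white}, and the weights in the proof are of the kind used in the theory of large deviations (cf. \cite{EI}). We replace the normalizing constant $\kappa_p$ of \cite{DU2} by a function. This creates terms of order $p$ in both \eqref{EL} and \eqref{EM}. The point is that their sum is almost a square.

\begin{proof}
Suppose the conclusion fails. By adding $d(\cdot,x_0)^4$ and a constant to $\phi$, we may assume that $h=\psi\circ u-\phi$ has on $K$ a strict local maximum $h(x_0)=0$. Choose a small closed ball $B=\overline B_{2r}(x_0)$ and constants $\alpha,\beta$ with $\alpha L^2>\beta$ such that
\[
h<0\text{ on }K\cap B\setminus\{x_0\},\qquad D^2\phi\le\beta\text{ on }B,\qquad D^2\psi\ge\alpha\text{ near }u(B).
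\]
Let $A=B\setminus B_r(x_0)$. Let $0\le\chi\le1$ be smooth, equal to $1$ on $B_r(x_0)$ and supported in $B_{3r/2}(x_0)$. Below, $\epsilon>0$ is small and fixed, and $C$ is independent of $\epsilon$ as well as $p$.

\emph{Step 1: the weight.} The compact set $A\cap\{h\ge0\}$ misses $K$, so $\Lambda$ is bounded away from $L$ on it. Hence, for small $\epsilon$,
\begin{equation}\label{annulus}
\max_A\Lambda e^{\epsilon h}<L.
\end{equation}
Put $h_p=\psi\circ u_p-\phi$ and $Z_p=\int_Be^{\epsilon ph_p}e_p$. Since $\Lambda(x_0)=L$ and $h(x_0)=0$, we can pass to a subsequence along which $Z_p^{1/p}$ has a limit in $[L,Le^{C\epsilon}]$. Define
\[
\kappa=Z_p^{-1/p}e^{\epsilon h_p},\qquad t_i=\kappa s_i,\qquad\rho=t_1^p+t_2^p=\kappa^pe_p.
\]
Then, using \eqref{annulus},
\begin{equation}\label{rho}
\int_B\rho=1,\qquad\int_A\rho\to0,\qquad|\kappa^{-1}-L|\le C\epsilon\ \text{ for large }p.
\end{equation}

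\emph{Step 2: the weighted energy lives where $t_i$ is close to $1$.} By \eqref{osc}, $\kappa^p$ varies by a bounded factor on balls of radius $2/p$. So Proposition~\ref{prop:RH} holds with $\rho$ in place of $e_p$. Summing over a cover of $\spt\chi$ with bounded overlap gives $\int\chi\rho^2\le Cp^6$.

Let $\theta=20\log p/p$. Where $t_i>1+\theta$ we have $t_i^{p+2}\le p^{-10}\rho^2$. Where $t_i<1-\theta$ we have $t_i^{p-2}\le p^{-10}$. On the remaining set we use $\int_B\rho=1$. Altogether,
\begin{equation}\label{variance}
\int\chi\,t_i^{p-2}(t_i^2-1)^2\le C\theta^2,\qquad\int\chi\,t_i^k\le C\quad(0\le k\le p+2).
\end{equation}

\emph{Step 3: the two equations.} Take
\[
Y=\chi\kappa^{p-2}(\nabla\psi)\circ u_p\ \text{ in \eqref{EL}},\qquad X=-\chi\kappa^p\nabla\phi\ \text{ in \eqref{EM}}.
\]
The second choice is allowed by Proposition~\ref{prop:RH}. Write $a_i=-d\phi(\xi_i)$ and $b_i=d\psi(du_p\xi_i)$. Then $d\kappa(\xi_i)=\epsilon\kappa(a_i+b_i)$, $|a_i|\le C$ and $|b_i|\le Ct_i$. The terms containing $d\chi$ are bounded by $C\int_A(\rho+t_1^{p-1})$, which tends to zero. The equations become
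\begin{align*}
\sum_i\int\chi\,t_i^{p-2}\Big[D^2\psi(du_p\xi_i,du_p\xi_i)+\epsilon(p-2)b_i(a_i+b_i)\Big]&=o(1),\\
\sum_i\int\chi\Big(t_i^p-\frac\rho p\Big)\Big[-D^2\phi(\xi_i,\xi_i)+\epsilon p\,a_i(a_i+b_i)\Big]&=o(1).
\end{align*}
Their sum reads $I_1+I_2+I_3=o(1)$, where
\begin{align*}
I_1&=\sum_i\int\chi\Big[t_i^{p-2}D^2\psi(du_p\xi_i,du_p\xi_i)-t_i^pD^2\phi(\xi_i,\xi_i)\Big],\\
I_2&=\epsilon p\sum_i\int\chi\,t_i^{p-2}(t_i^2a_i+b_i)(a_i+b_i),\\
I_3&=\frac1p\int\chi\rho\,\Delta\phi-\epsilon\sum_i\int\chi\,(2t_i^{p-2}b_i+\rho a_i)(a_i+b_i).
\end{align*}
By \eqref{rho},
\[
I_1\ge\int\chi(\alpha\kappa^{-2}-\beta)\rho\ge\alpha L^2-\beta-C\epsilon-o(1).
\]
Completing the square gives $(t^2a+b)(a+b)\ge-\frac14(t^2-1)^2a^2$. So \eqref{variance} implies $I_2\ge-Cp\theta^2=-o(1)$. It also implies $|I_3|\le C\epsilon+o(1)$. Letting $p\to\infty$ we obtain $\alpha L^2-\beta\le C\epsilon$, which is false for small $\epsilon$.
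\end{proof}

\section{The structure of the stretch locus}\label{sec:lam}

In this section we prove Theorem~\ref{thm:main}. The maximum principle gives comparison with cones on $K$. From there we follow the Kirszbraun--Valentine argument as it is used in \cite[Sections 3 and 5]{GK}.

\subsection{Comparison with cones}

\begin{proposition}\label{prop:cones}
For all $x_0\in K$, $y\in\HH$ and $r>0$, there is $x\in K$ with $d(x,x_0)=r$ and $d(u(x),y)\ge Lr$.
\end{proposition}
\begin{proof}
Otherwise $d(u,y)<L'r$ on $K\cap\partial B_r(x_0)$ for some $1<L'<L$. The functions $\psi=\cosh d(\cdot,y)$ and $\phi=\cosh(L'd(\cdot,x_0))$ are smooth. Both eigenvalues of $D^2\psi$ equal $\psi$. Those of $D^2\phi$ are $(L')^2\phi$ and $L'\sinh(L'd)\coth d\le(L')^2\phi$.

Now $\psi\circ u-\phi$ is nonnegative at $x_0$ and negative on $K\cap\partial B_r(x_0)$. So its maximum on $K\cap\overline B_r(x_0)$ is attained at an interior point, where $\psi\circ u\ge\phi$. At this point Theorem~\ref{thm:max} gives $L^2\psi\circ u\le(L')^2\phi$, a contradiction.
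\end{proof}

\begin{lemma}\label{lem:angle}
Let $f:\HH\to\HH$ be $L$-Lipschitz, $L>1$. Suppose $f$ stretches two segments which start at one point and make an angle $\theta$. Then their images make an angle $\hat\theta\le\theta$, with equality only if $\theta\in\{0,\pi\}$. In particular, stretched segments cannot cross.
\end{lemma}
\begin{proof}
Shorten the segments to a common length $r$. The distance $d$ between their other endpoints satisfies $\sinh(d/2)=\sinh r\sin(\theta/2)$, and similarly in the target. The function $g(t)=\sinh(L\sinh^{-1}t)$ is strictly convex for $t\ge0$, and $g(0)=0$. Hence
\[
\sinh(Lr)\sin(\hat\theta/2)\le g\big(\sinh r\sin(\theta/2)\big)\le\sinh(Lr)\sin(\theta/2),
\]
and the last inequality is strict for $0<\theta<\pi$. At a crossing, two adjacent angles would both decrease, although their sum remains $\pi$.
\end{proof}

\begin{theorem}\label{thm:K}
The sets $K$ and $\lambda_u$ coincide. They form a geodesic lamination whose leaves are stretched by $u$.
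\end{theorem}
\begin{proof}
Let $x_0\in K$ and $r>0$. Let $R$ be the compact set of $x\in\partial B_r(x_0)$ for which $[x_0,x]$ is stretched. It is nonempty by Proposition~\ref{prop:cones} with $y=u(x_0)$. For $x\in R$, let $v_x$ and $\eta_x$ be the initial unit vectors of $[x_0,x]$ and of its image.

The convex hull of the $\eta_x$ contains $0$. If not, some vector has positive inner product with all of them. Moving $y$ slightly from $u(x_0)$ in its direction makes $d(u,y)<Lr$ on all of $\partial B_r(x_0)$, contrary to Proposition~\ref{prop:cones}.

Write $\sum c_k\eta_{x_k}=0$ with $c_k>0$. By Lemma~\ref{lem:angle},
\[
0=\sum_{k,l}c_kc_l\cos\hat\theta_{kl}\ge\sum_{k,l}c_kc_l\cos\theta_{kl}=\Big|\sum_kc_kv_{x_k}\Big|^2\ge0.
\]
So $\hat\theta_{kl}=\theta_{kl}\in\{0,\pi\}$ for all $k,l$, and the value $\pi$ occurs. Thus $x_0$ is the midpoint of a stretched segment of length $2r$. As $r$ varies these segments do not cross, so they form a complete stretched geodesic.

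A stretched geodesic lies in $\lambda_u$, and $\lambda_u\subset K$. Hence $K=\lambda_u$ is the union of the stretched geodesics. They are disjoint and their union is closed.
\end{proof}

\begin{remark}
Theorems~\ref{thm:max} and~\ref{thm:K} hold for closed hyperbolic manifolds of any dimension $n$. The H\"older exponent becomes $1-n/p$, the space $L^2$ in Proposition~\ref{prop:RH} becomes $L^{n/(n-1)}$, and the number $20$ in Step 2 becomes a constant depending on $n$. The proofs are otherwise the same.
\end{remark}

\subsection{The additional leaves}
A geodesic lamination $\mu$ on a closed surface consists of finitely many minimal sublaminations and finitely many isolated leaves, each end of which spirals to a minimal sublamination (cf. \cite[Theorem I.4.2.8]{CEG}). Let $T^1\mu$ be the set of unit vectors tangent to its leaves. Forward and backward limit sets of oriented leaves are always taken in $T^1\mu$.

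Let $f_0,f_1$ be best Lipschitz maps and suppose that $f_0$ stretches the leaves of $\mu$. For $v\in T^1\mu$, let $\ell$ be a lift of the leaf with initial vector $v$, and write $f_0(\ell(t))=\hat\ell(Lt)$. Define the \emph{shift} $\tau(v)$ of $f_1$ relative to $f_0$ by requiring that $\hat\ell(\tau(v))$ be the point of $\hat\ell$ nearest to $f_1(\ell(0))$.

\begin{lemma}\label{lem:shift}
The shift is continuous, satisfies $\tau(-v)=-\tau(v)$, and is non-increasing along oriented leaves. Furthermore:
\begin{itemize}
\item[$(i)$] It is constant along $\ell$ if and only if $f_1$ stretches $\ell$, and then $f_1(\ell(t))=\hat\ell(Lt+\tau)$.
\item[$(ii)$] It takes constant values $\tau_-(\ell)\ge\tau_+(\ell)$ on the backward and forward limit sets of $\ell$.
\item[$(iii)$] Every minimal sublamination of $\mu$ is contained in $\lambda$.
\end{itemize}
\end{lemma}
\begin{proof}
Continuity and oddness are clear. Projection to $\hat\ell$ does not increase distances, and it strictly decreases the distance between distinct points unless both lie on $\hat\ell$. This gives monotonicity and one direction of $(i)$. Conversely, if $f_1$ stretches $\ell$, its image is a geodesic at bounded distance from $\hat\ell$, hence equal to $\hat\ell$. Part $(ii)$ follows from monotonicity and continuity. Finally, the forward limit set of a leaf of a minimal sublamination is flow invariant and projects onto that sublamination. So $(i)$ and $(ii)$ show that all its leaves are stretched by every best Lipschitz map $f_1$.
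\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorems~\ref{thm:GK} and~\ref{thm:K}, $\lambda$ is a sublamination of $\lambda_u$. By Lemma~\ref{lem:shift}$(iii)$ it contains all minimal sublaminations of $\lambda_u$. This proves $(i)$. Parts $(ii)$ and $(iii)$ follow from $K=\lambda_u$ and Lemmas~\ref{lem:lower} and~\ref{lem:Lambda}.
\end{proof}

\section{Optimality}\label{sec:opt}

In this section we prove Theorem~\ref{thm:opt}. Near a closed leaf, translation along the image geodesic is a symmetry of the problem. The corresponding conservation law prevents $\lambda_u$ from leaving the closed leaf without also arriving at it.

\subsection{Closed leaves}

\begin{lemma}\label{lem:field}
Let $\hat\ell$ be a unit speed geodesic in $\HH$ and $\cK$ a Killing field with $\langle\cK,\hat\ell'\rangle=1$. Near $\hat\ell([0,1])$ there is a smooth vector field $Y$, equal to $\cK$ near $\hat\ell(0)$ and to $0$ near $\hat\ell(1)$, such that the form $V\mapsto\langle D_VY,V\rangle$ is nonpositive everywhere and negative definite at $\hat\ell(1/2)$.
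\end{lemma}
\begin{proof}
Use Fermi coordinates, in which the metric is $\cosh^2y\,dt^2+dy^2$. The fields $\partial_t$ and $\cK-\partial_t$ are Killing, and the second is normal to $\hat\ell$ along $\hat\ell$. Let $0\le\omega(t)\le1$ be supported in $[\frac14,\frac34]$ and equal to $1$ on $[\frac13,\frac23]$. Let $\theta_1(t),\theta_2(t)$ be non-increasing, equal to $1$ near $0$ and to $0$ near $1$, with $\theta_1'\le-1$ on $[\frac14,\frac34]$ and $\spt\theta_2'\subset[\frac13,\frac23]$. Set
\[
Y=\theta_1\partial_t+\theta_2(\cK-\partial_t)-A\omega^2y\,\partial_y.
\]
If $V$ has orthonormal components $V_1,V_2$, then $\langle D_V(y\partial_y),V\rangle\ge V_2^2$. Hence, with $C$ independent of $A$,
\[
\langle D_VY,V\rangle\le\theta_1'V_1^2+C\omega|y|V_1^2+C(1+A|y|)\,\omega|V_1V_2|-A\omega^2V_2^2.
\]
For $A$ large and $|y|\le1/A$ this is at most $\frac12\theta_1'V_1^2-\frac12A\omega^2V_2^2$.
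\end{proof}

\begin{proposition}\label{prop:source}
If an oriented closed leaf $\gamma$ of $\lambda_u$ is the backward limit of a non-closed oriented leaf of $\lambda_u$, then it is also the forward limit of one.
\end{proposition}
\begin{proof}
Suppose not. In a thin annulus around $\gamma$, the lamination $\lambda_u$ consists of $\gamma$ and finitely many spiraling half-leaves. Oriented away from $\gamma$, they all have the oriented curve $\gamma$ as backward limit. Parametrize them so that the rays $\ell_k((-\infty,1/L])$ are disjoint and lie in the annulus.

Lift the annulus to $\HH$. The map $u$ sends the lift of $\gamma$ to an oriented geodesic $\hat\gamma$. Let $\cK$ be the Killing field of unit speed translation along $\hat\gamma$. It is invariant under the holonomy of $\gamma$, so $\cK\circ u_p$ is defined on the annulus. The image $\hat\ell_k$ of $\ell_k$ is backward asymptotic to $\hat\gamma$. Since $\langle\cK,\hat\ell_k'\rangle$ is constant, it equals $1$. Let $Y_k$ be the field of Lemma~\ref{lem:field} for $\hat\ell_k$.

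Define $Y$ to be $\cK\circ u_p$ near $\gamma\cup\bigcup_k\ell_k((-\infty,0])$, to be $Y_k\circ u_p$ near $\ell_k([0,1/L])$, and to be zero near the closure of the rest of $\lambda_u$. These compact sets meet only at the points $\ell_k(0)$ and $\ell_k(1/L)$, near which the definitions agree. So for large $p$ the section $Y$ is defined on a fixed neighborhood $U$ of $\lambda_u$. We have $\langle\cS_p,DY\rangle\le0$ on $U$, and $\langle\cS_p,DY\rangle\le-c\,e_p$ on a fixed ball $B$ around $\ell_1(1/(2L))$.

Let $0\le\chi\le1$ be supported in $U$ and equal to $1$ near $\lambda_u\cup\overline B$. Testing \eqref{EL} with $\chi Y$ gives
\[
c\int_Be_p\le C\int|d\chi|\,|\cS_p|.
\]
Since $\spt d\chi$ misses $K=\lambda_u$, the right side is $O((L')^p)$ for some $L'<L$. But the center of $B$ belongs to $K$, a contradiction.
\end{proof}

\subsection{The optimality theorem}
Let $f$ be an optimal map and let $\tau$ be its shift relative to $u$, defined on $T^1\lambda_u$. By Lemma~\ref{lem:shift}, $\tau$ is constant along the leaves of $\lambda$. A finite union of leaves is dense in $\lambda$, so $\tau$ takes finitely many values on $T^1\lambda$. Hence $|\tau|$ is constant on each component of $\lambda$. If this constant is not zero, the condition $\tau>0$ orients the component.

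\begin{lemma}\label{lem:criterion}
If every component of $\lambda$ on which $\tau\ne0$ is a closed geodesic, then $u$ is optimal.
\end{lemma}
\begin{proof}
Suppose $\lambda_u\ne\lambda$. The finitely many oriented leaves $\ell$ of $\lambda_u\setminus\lambda$ are not stretched by $f$, so they satisfy $\tau_-(\ell)>\tau_+(\ell)$. Choose one with $\tau_-(\ell)$ largest. Comparison with the reversed leaf gives $\tau_-(\ell)\ge-\tau_+(\ell)>-\tau_-(\ell)$. Thus $\tau_-(\ell)>0$, and the backward limit of $\ell$ is an oriented closed geodesic $\gamma$ which is a component of $\lambda$.

By Proposition~\ref{prop:source}, $\gamma$ is the forward limit of a non-closed leaf $\ell'$ of $\lambda_u$. This leaf is not in $\lambda$, because $\gamma$ is a component. Then $\tau_-(\ell')>\tau_+(\ell')=\tau_-(\ell)$, contrary to the choice of $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:opt}]
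Case $(i)$ is immediate from Lemma~\ref{lem:criterion}.

In case $(ii)$, let $\iota$ and $\hat\iota$ be the hyperelliptic involutions of $M$ and $N$. In genus two, $\iota$ is central in the mapping class group and acts by $-1$ on $H_1(M)$. It preserves every simple closed geodesic (cf. \cite{HS}), and therefore every measured lamination. The operation $f\mapsto\hat\iota\circ f\circ\iota$ preserves our homotopy class. It fixes $u_p$ by Corollary~\ref{cor:unique}, and so it fixes $u$. We may assume that it fixes $f$, since the midpoint of two optimal maps is optimal by convexity of the distance. Then $\tau$ is invariant under $\iota$.

Let $\lambda'$ be a component of $\lambda$ on which $\tau\ne0$, oriented by $\tau>0$. Let $\mu$ be a minimal sublamination of $\lambda'$, equipped with a transverse measure. The involution preserves $\mu$, its measure and its orientation. Hence the homology class of $\mu$ is zero. If $\mu$ were not a closed curve, a long leaf segment closed up by a short transversal of positive measure would have nonzero intersection with this class. So $\mu$ is a separating closed geodesic.

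In genus two there are no two disjoint such geodesics. Any other leaf of $\lambda'$ must therefore spiral to $\mu$ at both ends, from the same side. Disjoint half-leaves on one side of $\mu$ spiral in the same direction, so the leaf would leave $\mu$ and return to it with opposite orientations. This is impossible as $\lambda'$ is oriented. Thus $\lambda'=\mu$, and Lemma~\ref{lem:criterion} applies.
\end{proof}

\section{The failure of optimality}\label{sec:ex}

In this section we prove Theorem~\ref{thm:ex}. Here $M$ and $N$ are two hyperbolic structures on one surface, and all maps are homotopic to the identity. We first show that an optimal infinity-harmonic map inherits a symmetry of a neighborhood of $\lambda$, even if the symmetry does not extend to $M$. We then construct surfaces for which no best Lipschitz map has this symmetry.

\subsection{Laminations in a one-holed torus}
Let $T\subset M$ be a one-holed torus with geodesic boundary, and fix a lift $\tilde T\subset\HH$. The axes of two standard generators of $\pi_1(T)$ cross. The half-turn $j$ about the crossing point conjugates both generators to their inverses. It preserves $\tilde T$ and induces the elliptic involution of $T$, which maps each simple closed geodesic in the interior to itself with reversed orientation. Let $\hat j$ be the half-turn defined in the same way from $N$. For a map $f:M\to N$ put
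\[
f^*=\hat j\circ f\circ j:\tilde T\to\HH.
\]
The maps $f$ and $f^*$ are equivariant for the same action of $\pi_1(T)$.

Let $\lambda_0\subset T$ be either a minimal lamination of irrational slope, or the Hausdorff limit of a simple closed geodesic under the powers of a Dehn twist about a curve crossing it once. In the second case $\lambda_0$ has one closed leaf and one spiraling leaf. In both cases the following standard facts hold.
\begin{itemize}
\item The lamination $\lambda_0$ is orientable and has a dense leaf. Each oriented leaf has the same forward and backward limit set.
\item The complement $T\setminus\lambda_0$ is an annulus with two spikes. Once $\lambda_0$ is oriented, its leaves run into one spike $\sigma_+$ and out of the other spike $\sigma_-$.
\item The elliptic involution preserves $\lambda_0$, reverses its orientation, and exchanges $\sigma_+$ with $\sigma_-$.
\end{itemize}
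We call $f$ \emph{symmetric} if $f^*=f$ on the preimage of $\lambda_0$ in $\tilde T$.

\subsection{The symmetry theorem}

\begin{theorem}\label{thm:sym}
Let $u$ be infinity-harmonic with $1<L<2$ and $\lambda_u=\lambda_0$. Then $u$ is symmetric.
\end{theorem}

For the rest of this subsection we assume that $u$ satisfies the hypotheses and is not symmetric.

The maps $u_p^*$ satisfy \eqref{EL} in the interior of $T$, have energy density $e_p\circ j$, and converge to $u^*$. The map $u^*$ stretches the leaves of $\lambda_0$ and is a bounded distance from $u$. So $u$ and $u^*$ send each leaf to the same geodesic and differ on it by a translation. Since there is a dense leaf, $d(u,u^*)$ is a constant $\delta_0>0$ on $\lambda_0$.

Choose neighborhoods $\Omega'\Subset\Omega$ of $\lambda_0$ in the interior of $T$ with $\delta_0/2<d(u,u^*)<2\delta_0$ on $\Omega$. We use the same letters for their preimages in $\tilde T$. On $\Omega$, let $\nu_p$ be the unit vector at $u_p$ which points toward $u_p^*$. Then $\nu_p:\Omega\to T^1\HH$ converges uniformly to the map $\nu$ defined in the same way from $u$ and $u^*$.

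Let $\cG$ be the generator of the geodesic flow on $T^1\HH$. The next lemma says that the image of the energy under $\nu_p$ is invariant under this flow, up to an exponentially small error.

\begin{lemma}\label{lem:flow}
There is $L_2<L$ with the following property. If $F$ is smooth on $T^1\HH$ and $\zeta$ is smooth with compact support in $\Omega'\subset\tilde T$, then for large $p$
\begin{equation}\label{flow}
\Big|\int\zeta\,(\cG F)(\nu_p)\,e_p\Big|\le C_{F,\zeta}\,L_2^p+\int|d\zeta|\,|F(\nu_p)|\,|\cS_p|.
\end{equation}
\end{lemma}
\begin{proof}
Let $\perp$ denote the component normal to the geodesic through $u_p$ and $u_p^*$. Put
\[
q_i=|(du_p\xi_i)^\perp|+|(du_p^*\xi_i)^\perp|,\qquad\cR_p=\sum_is_i^{p-2}q_i^2.
\]
Apply Lemma~\ref{lem:conv}$(iii)$ with $f_0=u_p$ and $f_1=u_p^*$. The field $V_i^\perp$ solves $V''=\delta^2V$, and $\delta$ stays in a compact subset of $(0,\infty)$. So the lower bound in that lemma is at least $cp\,\cR_p$. Add the inequality with the two maps interchanged, whose lower bound is nonnegative. The energy densities cancel, and we obtain on $\Omega$
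\[
c\,\cR_p\le-\langle\cS_p,Dw\rangle-\langle\cS_p^*,Dw^*\rangle.
\]
Here $w=\exp_{u_p}^{-1}u_p^*$, $w^*=\exp_{u_p^*}^{-1}u_p$ and $\cS_p^*=S_{p-1}(du_p^*)$. All terms descend to $T$.

Multiply by a cutoff $\chi\ge0$ on $T$, supported in $\Omega$ and equal to $1$ on $\Omega'$, and use \eqref{EL} for both maps. Neither $\spt d\chi$ nor its image under the involution meets $K=\lambda_0$. Hence, for some $L_1<L$,
\begin{equation}\label{R}
\int_T\chi\cR_p\le C\int_T|d\chi|\big(|\cS_p|+|\cS_p^*|\big)\le CL_1^p.
\end{equation}

Moving $u_p^*$ along the connecting geodesic does not change $\nu_p$, and moving $u_p$ along it changes $\nu_p$ by the geodesic flow. Therefore
\[
D_{\xi_i}\nu_p=O(q_i),\qquad d\big(F(\nu_p)\big)(\xi_i)=\langle du_p\xi_i,\nu_p\rangle(\cG F)(\nu_p)+O(q_i).
\]
Also $\langle du_p\xi_i,\nu_p\rangle^2=s_i^2+O(s_iq_i)$. It follows that on $\spt\zeta$
\[
\big\langle\cS_p,D(F(\nu_p)\nu_p)\big\rangle=(\cG F)(\nu_p)\,e_p+O\Big(\sum_is_i^{p-1}q_i\Big).
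\]
The last sum is at most $(e_p\cR_p)^{1/2}$. By \eqref{R}, its integral over $\spt\zeta$ is $O((LL_1)^{p/2})$. Testing \eqref{EL} with $\zeta F(\nu_p)\nu_p$ gives \eqref{flow} with $L_2=(LL_1)^{1/2}$.
\end{proof}

We apply this inside a spike. Choose upper half-plane coordinates $a+ie^t$ on the domain in which a lift of $\sigma_+$ to $\tilde T$ is bounded by the leaves $\{a=0\}$ and $\{a=1\}$. Their images are asymptotic geodesics, and they are distinct because $u$ is a quasi-isometry. Choose coordinates $\hat a+ie^{\hat t}$ on the target in which they are $\{\hat a=0\}$ and $\{\hat a=1\}$. Let $H=\hat t\circ u$. Since $\hat t$ is $1$-Lipschitz and $\{a=0\}$ is stretched, there is a constant $c_0$ such that
\begin{equation}\label{height}
|H(a,t)-Lt-c_0|\le Le^{-t}\qquad(0\le a\le1).
\end{equation}

Let $\Sigma=\{0\le a\le1,\ t\ge t_0\}$. We fix $t_0$ so large that $Le^{-t_0}\le1$, $\Sigma\subset\Omega'$, $\Sigma$ meets $\lambda_u$ only in its two vertical sides, and $d\hat t(\nu)$ does not vanish on $\Sigma$. The last condition can be met because $\nu$ is uniformly continuous and $d\hat t(\nu)=\pm1$ on $\{a=0\}$. Let
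\[
\Sigma_{\rm mid}=\{x\in\Sigma:\ \tfrac13\le\hat a(u(x))\le\tfrac23\}.
\]

\begin{lemma}\label{lem:spike}
There is $L_3<L$ such that $\Lambda\le L_3$ on $\Sigma_{\rm mid}\cap\{t\ge t_0+3\}$.
\end{lemma}
\begin{proof}
The compact set $\Sigma_{\rm mid}\cap\{t=t_0\}$ misses $K$. Choose $L_3\in[L_2,L)$ with $\Lambda\le L_3$ on it. Let $x_0\in\Sigma_{\rm mid}\cap\{t\ge t_0+3\}$ and $L_4>L_3$. We show that $\Lambda(x_0)\le L_4$.

Let $G(x)$ be the unoriented geodesic tangent to $\nu(x)$, and let $G_0=G(x_0)$. On the vertical sides of $\Sigma$, $G(x)$ is $\{\hat a=0\}$ or $\{\hat a=1\}$, so it differs from $G_0$. Consider the box $\Sigma_1=\Sigma\cap\{t\le t_1\}$ with $t_1$ large. By \eqref{height}, $H<H(x_0)$ on its bottom and $H>H(x_0)$ on its top. We choose a smooth monotone function $b\ge0$ with $b'(H(x_0))\ne0$ as follows.
\begin{itemize}
\item If $G_0$ is not vertical, then $\hat t$ is bounded above on $G_0$, so $G\ne G_0$ on the top when $t_1$ is large. Take $b$ non-decreasing and zero near the values of $H$ on the bottom.
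\item If $G_0$ is vertical, a point of the bottom with $G=G_0$ belongs to $\Sigma_{\rm mid}$, so $\Lambda\le L_3$ there. Take $b$ non-increasing and zero near the values of $H$ on the top.
\end{itemize}
In both cases the compact set
\[
Z=\{x\in\Sigma_1:\ \Lambda(x)\ge L_4,\ H(x)\in\spt b\}
\]
satisfies $G_0\notin G(Z\cap\partial\Sigma_1)$. So $\partial\Sigma_1$ has a compact neighborhood $W$ in $\Sigma_1$ with $x_0\notin W$ and $G_0\notin G(Z\cap W)$.

Let $\zeta\ge0$ be supported in the interior of $\Sigma_1$ and equal to $1$ on $\Sigma_1\setminus W$. Let $\Theta\ge0$ be a smooth function on the space of geodesics with $\Theta(G_0)=1$ and with support disjoint from $G(Z\cap W)$. Regard $\Theta$ as a flow invariant function on $T^1\HH$, and take $F=\Theta\,b(\hat t)$ in \eqref{flow}.

We have $(\cG F)(v)=\Theta(v)\,b'(\hat t)\,d\hat t(v)$. So for large $p$ the integrand on the left of \eqref{flow} has a fixed sign, and its absolute value is at least $c\,e_p$ near $x_0$. On the right, $\Lambda<L_4$ on the compact set
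\[
\{x\in W:\ G(x)\in\spt\Theta,\ H(x)\in\spt b\},
\]
and $|d\zeta|F(\nu_p)$ is eventually supported in any given neighborhood of this set. By Lemma~\ref{lem:Lambda}$(i)$ the right side is $O(L_4^p)$. Hence $\Lambda(x_0)\le L_4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
Consider the rectangle $0\le a\le1$, $r\le t\le r+1$, with $r\ge t_0+3$. On each horizontal segment, $\hat a\circ u$ goes from $0$ to $1$, and by \eqref{height} its derivative in $a$ is at most $Ce^{(L-1)r}$ in absolute value. So $\Sigma_{\rm mid}$ meets the rectangle in a set of $da\,dt$-measure at least $ce^{-(L-1)r}$.

Almost everywhere $\partial_tH\le L$. By Lemmas~\ref{lem:Lambda}$(ii)$ and~\ref{lem:spike}, $\partial_tH\le L_3$ almost everywhere on this part of $\Sigma_{\rm mid}$. Using \eqref{height} again,
\[
c(L-L_3)e^{-(L-1)r}\le\int_0^1\!\!\int_r^{r+1}(L-\partial_tH)\,dt\,da\le2Le^{-r}.
\]
Since $L<2$, this is false for large $r$.
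\end{proof}

\subsection{The construction of the examples}
We use Thurston's stretch maps \cite[Sections 2 and 4]{thurston}. Let $\mu$ be a lamination on $M$ whose complementary regions are ideal triangles. There is a continuous path $M(\mu,L)$, $L\ge1$, in Teichm\"uller space, starting at $M$, and an $L$-Lipschitz homeomorphism $M\to M(\mu,L)$ which stretches the leaves of $\mu$. In each triangle it takes the horocyclic arc of length $w\le1$ across a corner to the horocyclic arc of length $w^L$. It is a best Lipschitz map, as is any map which stretches a complete geodesic by its Lipschitz constant.

Assume now that $M$ has genus $g\ge3$. The completion of $M\setminus\lambda_0$ is a surface of genus $g-1$ with one boundary circle, from which two points $\sigma_\pm$ have been removed. An ideal triangulation of it with vertices $\sigma_\pm$ has $4g-4$ triangles, and its edges can be realized by geodesics.

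\begin{lemma}\label{lem:triang}
There is such a triangulation with an edge from $\sigma_+$ to $\sigma_+$, an edge from $\sigma_-$ to $\sigma_-$, and different numbers $k_+$ and $k_-$ of corners at $\sigma_+$ and $\sigma_-$.
\end{lemma}
\begin{proof}
Cut off a piece of genus one by a loop at $\sigma_+$, and a piece of genus $g-2\ge1$ by a disjoint loop at $\sigma_-$. A quadrilateral remains. Triangulate the three pieces. The first has three triangles, so it contributes nine corners at $\sigma_+$, and the quadrilateral contributes three more. Now flip the first loop. It becomes an edge from $\sigma_+$ to $\sigma_-$, so
\[
k_+=11,\qquad k_-=12g-23\ge13.
\]
The interior edges of the first piece and the loop at $\sigma_-$ are still edges.
\end{proof}

Let $\mu$ be the union of $\lambda_0$ and the edges of this triangulation.

\begin{proposition}\label{prop:nosym}
For all $L_0>1$ close enough to $1$, no best Lipschitz map from $M$ to $N_0=M(\mu,L_0)$ is symmetric.
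\end{proposition}
\begin{proof}
Let $f$ be the stretch map. The corners divide a horocyclic arc across $\sigma_+$ in fixed proportions $\alpha_1,\dots,\alpha_{k_+}$, and one across $\sigma_-$ in proportions $\beta_1,\dots,\beta_{k_-}$. So $f$ maps the arcs of small length $w$ across the two spikes to horocyclic arcs of lengths
\[
w^{L_0}\sum_k\alpha_k^{L_0}\qquad\text{and}\qquad w^{L_0}\sum_k\beta_k^{L_0}.
\]
The endpoints of the two arcs lie on $\lambda_0$ and are exchanged by the involution. The length of a horocyclic arc is determined by the distance between its endpoints. Hence the two sums agree if $f$ is symmetric. Their difference is an entire function of $L_0$, equal to $k_+-k_-\ne0$ at $0$, so its zeros are isolated. Thus $f$ is not symmetric for $L_0>1$ close to $1$.

It remains to show that every best Lipschitz map $f_1$ agrees with $f$ on $\lambda_0$. Let $\tau$ be its shift relative to $f$, defined on $T^1\mu$. By Lemma~\ref{lem:shift} and the properties of $\lambda_0$, it equals a constant $\tau_0$ on the positively oriented tangent vectors of $\lambda_0$, and $-\tau_0$ on the others. An edge from $\sigma_+$ to $\sigma_+$ leaves the spike against the orientation and returns along it, so $-\tau_0\ge\tau_0$. An edge from $\sigma_-$ to $\sigma_-$ gives $\tau_0\ge-\tau_0$. Hence $\tau_0=0$, and $f_1=f$ on $\lambda_0$ by Lemma~\ref{lem:shift}$(i)$.
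\end{proof}

A small perturbation of $N_0$ now reduces the canonical lamination to $\lambda_0$.

\begin{proof}[Proof of Theorem~\ref{thm:ex}]
Fix $L_0\in(1,2)$ as in Proposition~\ref{prop:nosym}, with stretch map $f:M\to N_0$. On $N_0$, form a lamination $\mu'$ from $\lambda_0$, the geodesic $\partial T$, one leaf from each of $\sigma_\pm$ spiraling to $\partial T$, and further leaves which cut the complement of $T$ into ideal triangles. No leaf of $\mu'\setminus\lambda_0$ has both ends in the spikes $\sigma_\pm$. So the only leaves common to $\mu$ and $\mu'$ are those of $\lambda_0$.

Let $N_\epsilon=N_0(\mu',1+\epsilon)$, with stretch map $f_\epsilon:N_0\to N_\epsilon$. The composition $f_\epsilon\circ f$ has Lipschitz constant $L=(1+\epsilon)L_0$ and stretches the leaves of $\lambda_0$, so it is a best Lipschitz map. We take $\epsilon>0$ so small that $L<2$.

We claim that the canonical lamination $\lambda$ of $(M,N_\epsilon)$ is $\lambda_0$. It contains $\lambda_0$ by Lemma~\ref{lem:shift}, since each leaf of $\lambda_0$ has the same forward and backward limit set. Conversely, let $\ell$ be a leaf of $\lambda$. Then $f$ stretches $\ell$ by $L_0$ and $f_\epsilon$ stretches $f(\ell)$ by $1+\epsilon$. By Lemma~\ref{lem:angle}, $\ell$ does not cross $\mu$ and $f(\ell)$ does not cross $\mu'$. The interior of an ideal triangle contains no complete geodesic. So $\ell$ is a leaf common to $\mu$ and $\mu'$, and the claim follows.

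Suppose that for a sequence $\epsilon\to0$ there are optimal infinity-harmonic maps $u^\epsilon:M\to N_\epsilon$. By Theorem~\ref{thm:sym} they are symmetric. Represent $N_\epsilon$ by metrics converging to that of $N_0$. By the Arzel\`a--Ascoli theorem, a subsequence of the $u^\epsilon$ converges to an $L_0$-Lipschitz map $M\to N_0$ homotopic to the identity. The half-turn $\hat j$ depends continuously on the holonomy, so the limit is symmetric. This contradicts Proposition~\ref{prop:nosym}.

Therefore, for all small $\epsilon>0$, no infinity-harmonic map $M\to N_\epsilon$ is optimal. By taking $L_0$ close to $1$ and then $\epsilon$ small, we make $N_\epsilon$ as close to $M$ as we wish.
\end{proof}

\end{document}
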